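\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\rel}[1]{\xrightarrow{\,#1\,}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\title[The derivative NLS hierarchy in $L^2$]{Global well-posedness of the derivative NLS hierarchy in $L^2(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every equation of the derivative NLS hierarchy on the line is globally well-posed, for data of any size, in the scaling-critical space $L^2$ and in $H^s$ for all $s>0$. The same holds for the vector and matrix hierarchies. All of these flows are also continuous in the weak topology of $L^2$. The proof rests on a Liouville theorem in the spectral parameter and uses no dispersive estimates.
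\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivative nonlinear Schr\"odinger equation
\begin{equation}\label{DNLS}\tag{DNLS}
i\tfrac d{dt}q+q''+i(qq^*q)'=0
\end{equation}
and the hierarchy of commuting flows to which it belongs. The unknown $q$ is a function on the line whose values are complex $r_1\times r_2$ matrices, and $'$ stands for $\p_x$. The scalar equation is a model for Alfv\'en waves and was shown to be integrable by Kaup and Newell \cite{KN}. The vector and matrix versions go back to \cite{Fordy,MD}.

To write down the hierarchy, let
\[
\sigma_3=\begin{bmatrix}I_{r_1}&0\\0&-I_{r_2}\end{bmatrix}
\qtq{and}
V=\begin{bmatrix}0&q\\-q^*&0\end{bmatrix},
\]
and define differential polynomials by $R_0=\sigma_3$, $R_1=iV$, and
\begin{equation}\label{recursion}
R_n=\begin{cases}
-\frac12\sigma_3\sum_{0<\ell<n}R_\ell R_{n-\ell}&\text{for even $n\geq2$},\\[1mm]
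\frac i2\sigma_3\bigl(R_{n-2}'-[V,R_{n-1}]\bigr)&\text{for odd $n\geq3$}.
\end{cases}
\end{equation}
The equation of order $j$ is then
\begin{equation}\label{Hj}\tag{DNLS$_j$}
\tfrac d{dt}V=-i2^{j-1}R_{2j-1}'.
\end{equation}
Taking $j=2$ recovers \eqref{DNLS}, while for scalar $q$ and $j=3$ we obtain
\[
\tfrac d{dt}q+\bigl(q''+3i|q|^2q'-\tfrac32|q|^4q\bigr)'=0.
\]

Each of these equations conserves the mass
\[
M(q)=\int\tr(qq^*)\,dx
\]
and is invariant under $q(t,x)\mapsto\sqrt h\,q(h^jt,hx)$. Thus $L^2$ is the critical space for all of them at once. There are two obstacles to working there. The first is that the nonlinearity, which contains terms such as $(|q|^{2j-2}q)'$, has no meaning for $q\in L^2$. The second is that mass might concentrate without the conservation laws noticing. Indeed, the algebraic soliton
\[
q_a(x)=\tfrac{2(1-ix)}{(1+ix)^2}e^{ix/2}
\]
and all of its rescalings have mass $4\pi$, and every higher polynomial conserved quantity vanishes on them.

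For the scalar equation with $j=2$, both obstacles have been overcome. Takaoka \cite{Tak} proved local well-posedness in $H^{1/2}$. Global well-posedness in $H^1$ was obtained for $M<2\pi$ by Hayashi and Ozawa \cite{HO} and for $M<4\pi$ by Wu \cite{Wu}. The mass restriction was removed in weighted spaces by Jenkins, Liu, Perry, and Sulem \cite{JLPS}, and in $H^{1/2}$ by Bahouri and Perelman \cite{BP}; see \cite{BLP} for bounds on higher norms and \cite{BP2} for the circle. Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} then showed that $L^2$-equicontinuity is preserved for large data, as had been conjectured in \cite{KNV}. Combining this with new local smoothing estimates, they and Ntekoume \cite{HKNV} proved global well-posedness in $L^2(\R)$.

The equicontinuity theorem of \cite{HKV} applies to the entire scalar hierarchy, and so raises the question of whether the entire hierarchy is well-posed in $L^2$. Our first result shows that it is.

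\begin{thm}\label{t:GWP}
Fix $r_1,r_2\geq1$, $j\geq2$, and $s\geq0$. For each $q_0\in H^\infty(\R)$ there is a unique solution $q\in C(\R;H^\infty)$ of \eqref{Hj} with $q(0)=q_0$. The map $(t,q_0)\mapsto q(t)$ extends uniquely to a continuous map $\R\times H^s\to H^s$. This extension conserves the mass and satisfies
\[
\sup_{t\in\R}\|q(t)\|_{H^s}\leq C_s\bigl(\|q_0\|_{H^s}\bigr)
\]
for a nondecreasing function $C_s$ that does not depend on $j$.
\end{thm}

For $j\geq3$, the closest earlier work that we know of is by Adams \cite{Adams}. He proved local well-posedness of the scalar equations of even order $j$ in $H^s$ for $s\geq\frac j4$, which is as far as a contraction argument can go. For the vector and matrix equations, we know of no earlier large-data global result in Sobolev spaces, even when $j=2$. A counterpart of Theorem~\ref{t:GWP} for the KdV hierarchy, in the subcritical space $H^{-1}(\R)$, is due to Klaus, Koch, and Liu \cite{KKL}, following \cite{BKV,KV}.

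We will construct all of the flows together. Let $\G$ be the additive group of entire functions $\varphi$ that are real on $\R$ and vanish at the origin, with the topology of locally uniform convergence. One should think of $\varphi$ as a dispersion relation.

\begin{thm}\label{t:Main}
Fix $r_1,r_2\geq1$. There are maps $\Phi_\varphi:L^2(\R)\to L^2(\R)$, for $\varphi\in\G$, with the following properties.

\smallskip\noindent\textup{(i)} $\Phi_0$ is the identity, $\Phi_{\varphi+\psi}=\Phi_\varphi\circ\Phi_\psi$, and $M(\Phi_\varphi q)=M(q)$.

\smallskip\noindent\textup{(ii)} If $\varphi_n\to\varphi$ in $\G$ and $q_n\wto q$ weakly in $L^2$, then $\Phi_{\varphi_n}q_n\wto\Phi_\varphi q$ weakly in $L^2$.

\smallskip\noindent\textup{(iii)} If $Q\subseteq L^2$ is bounded and equicontinuous, then so is $\{\Phi_\varphi q:\varphi\in\G,\ q\in Q\}$.

\smallskip\noindent\textup{(iv)} For each $s\geq0$, the map $(\varphi,q)\mapsto\Phi_\varphi q$ is continuous from $\G\times H^s$ to $H^s$, and $\|\Phi_\varphi q\|_{H^s}\leq C_s(\|q\|_{H^s})$ uniformly in $\varphi$.

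\smallskip\noindent\textup{(v)} Let $\varphi(k)=2^{j-1}k^j$ and $q_0\in H^j$. On any time interval containing $0$, the function $\Phi_{t\varphi}q_0$ is the unique solution of \eqref{Hj} in $C_tH^j$ with initial data $q_0$.
\end{thm}

Theorem~\ref{t:GWP} is an immediate consequence of parts (i), (iv), and (v). To our knowledge, part (ii) is new even for the scalar equation \eqref{DNLS}. It says that a bubble of any bounded mass, concentrating at a point, has no effect in the limit on the rest of the solution. Part (iii) extends the equicontinuity of orbits proved in \cite{HKV} to matrix potentials. The proofs below are self-contained; in particular, they do not use the results of \cite{BP,HKNV,HKV}.

We do not claim that rough solutions satisfy \eqref{Hj} in the sense of distributions. They are limits of smooth solutions, and they also have an intrinsic characterization, which we now describe.

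The Kaup--Newell spectral problem is
\begin{equation}\label{KN}
\psi'=A\psi\qtq{with}A=-i\lambda^2\sigma_3+\lambda V.
\end{equation}
For $q\in L^2$ and almost every $\lambda\in\C$, it has a matrix solution $m(x,\lambda;q)e^{-i\lambda^2x\sigma_3}$ with $m$ bounded and $m\to I$ as $x\to-\infty$. As a function of $\lambda$, the matrix $m$ may have poles, and it may be very singular where $\lambda^2$ is real. We will define $\tilde q=\Phi_\varphi q$ by the requirement that these singularities cancel:
\begin{equation}\label{intro T}
T(x,\lambda)=m(x,\lambda;\tilde q)\,e^{-i\varphi(\lambda^2)\sigma_3}\,m(x,\lambda;q)^{-1}\quad\text{is entire in $\lambda$.}
\end{equation}
Smooth solutions have this property, with $T$ the propagator of the time half of the Lax pair.

The one estimate that we need is that $(\log|m|)^{1/2}$ has bounded averages over all discs centered at $\lambda=0$, with a bound depending only on the mass. This weak information is enough to control an entire function pointwise. Liouville's theorem then shows that \eqref{intro T} determines $\tilde q$. A second application of Liouville's theorem shows that \eqref{intro T} survives weak limits. Consequently, $\Phi_\varphi q$ may be constructed as a weak limit of regularized flows.

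A weak limit can lose mass, so at first we know only that $M(\Phi_\varphi q)\leq M(q)$. However, uniqueness forces $\Phi_{-\varphi}\Phi_\varphi q=q$, and so the opposite inequality holds too. This is how concentration is excluded, and it turns weak continuity into strong continuity.

Several ingredients come from earlier work. The solutions $m$ are those of Beals and Coifman \cite{BC}, adapted to \eqref{KN} by Lee \cite{Lee}. The relation \eqref{intro T} is a form of the dressing method \cite{SW,ZS}; entire matrix functions acting on Weyl solutions have been used to describe the KdV and Toda flows by Kotani \cite{Kot} and Remling \cite{Rem}. The regularized flows are those of the method of commuting flows \cite{KNV,KV}. The observation that most scales are perturbative, whatever the mass, is taken from \cite{HKV,KNV}. What we add is the averaged bound on $m$ and the uniqueness and weak stability of \eqref{intro T} that follow from it.

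The paper is arranged as follows. Section~\ref{S:2} constructs $m$ and proves the averaged bound. Section~\ref{S:3} contains the two Liouville arguments. In Section~\ref{S:4} we construct $\Phi$ and prove parts (i) and (ii) of Theorem~\ref{t:Main}, together with continuity in $L^2$. Parts (iii), (iv), and (v) are proved in Sections~\ref{S:5}, \ref{S:6}, and~\ref{S:7}, respectively.

\subsection{Notation}
We write $|\cdot|$ for the Hilbert--Schmidt norm of a matrix, so that $M(q)=\|q\|_{L^2}^2$. All constants may depend on $r_1$ and $r_2$. For a square matrix $X$ of size $r_1+r_2$, we write $X_d$ and $X_o$ for its block diagonal and block off-diagonal parts. Throughout, $k=\lambda^2$, $\C^+=\{\Im k>0\}$, and $D_\rho=\{|\lambda|<\rho\}$.

The Fourier transform is unitary, and $q_{\leq N}$, $q_{>N}$ denote sharp frequency restrictions. We set $B_M=\{q:\|q\|_{L^2}^2\leq M\}$. A set $Q\subseteq B_M$ is \emph{equicontinuous} if $\sup_{q\in Q}\|q_{>N}\|_{L^2}\to0$ as $N\to\infty$.

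Finally, $U(x,\lambda;q)$ is the matrix solution of \eqref{KN} with $U=I$ at $x=0$. It is entire in $\lambda$ and equals $I$ when $\lambda=0$. Moreover,
\begin{equation}\label{U weak}
q_n\wto q\text{ in $L^2$}\quad\Longrightarrow\quad U(x,\lambda;q_n)\to U(x,\lambda;q)\text{ for all $x$ and $\lambda$}.
\end{equation}
Indeed, by Gronwall's inequality these functions are bounded in $H^1_{\mathrm{loc}}$, and every locally uniform limit point solves the integral form of \eqref{KN}.

\section{The Jost solutions}\label{S:2}

The goal of this section is Proposition~\ref{p:Average}. A matrix $me^{-ikx\sigma_3}$ solves \eqref{KN} if and only if
\begin{equation}\label{m eqn}
m'=-ik[\sigma_3,m]+\lambda Vm,\qtq{that is,}m(x)=U(x)m(0)e^{ikx\sigma_3}.
\end{equation}
Since $\tr V=0$, the determinant of any solution of \eqref{m eqn} is independent of $x$.

\begin{lem}\label{l:Jost}
Let $q\in B_M$, $k\in\C^+$, and $\omega=|k|/\Im k$. Then \eqref{m eqn} has a solution
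\[
W=\begin{bmatrix}u_-&v_+\\v_-&u_+\end{bmatrix}
\qtq{with}v_\pm\in H^1,\quad u_\pm'\in L^1,\quad u_\pm(\pm\infty)=I,
\]
and $\|W\|_{L^\infty}\lesssim e^{M\omega}$. It is holomorphic in $\lambda$ and obeys $W(-\lambda)=\sigma_3W(\lambda)\sigma_3$. For fixed $\lambda$, the maps $q\mapsto W\in L^\infty$ and $q\mapsto v_\pm\in L^2$ are bounded and Lipschitz on $B_M$.
\end{lem}

\begin{proof}
For the first block column, we solve
\begin{equation}\label{Volterra}
u_-(x)=I+\lambda\int_{-\infty}^xqv_-\,dy,\qquad v_-(x)=-\lambda\int_{-\infty}^xe^{2ik(x-y)}q^*u_-\,dy
\end{equation}
by iteration. The function $h(x)=\int_{-\infty}^xe^{-2\Im k(x-y)}|q(y)|\,dy$ satisfies
\[
|k|\int|q|h\,dx\leq\tfrac12M\omega\qtq{and}|\lambda|\,\|h\|_{L^\infty}\leq\tfrac12\sqrt{M\omega}.
\]
The $n$th term of the series for $u_-$ is a polynomial of degree $2n$ in $q$ and $q^*$, holomorphic in $k$, and bounded by a multiple of $\frac1{n!}(|k|\int_{-\infty}^x|q|h)^n$. Also $|v_-|\leq|\lambda|\,h\,\|u_-\|_{L^\infty}$. This gives the bounds. The Lipschitz property follows in the same way, with $|q|+|\tilde q|+|q-\tilde q|/\|q-\tilde q\|_{L^2}$ as a common majorant. The second column is constructed likewise from $+\infty$.
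\end{proof}

We now define the holomorphic function
\[
a(k;q)=\det W=\det u_-(+\infty)=\det u_+(-\infty),\qquad k\in\C^+.
\]
In the scalar case, this is the reciprocal of the transmission coefficient. When $k\in\C^+$ and $a(k)\neq0$, we set
\[
m(x,\lambda;q)=W(x)W(-\infty)^{-1}\qtq{and}m(x,\bar\lambda;q)=\bigl[m(x,\lambda;q)^*\bigr]^{-1}.
\]
The points $\lambda$ at which $m$ has now been defined will be called \emph{regular} for $q$. As $V^*=-V$, at every regular point $m$ is a bounded solution of \eqref{m eqn} with $\det m=1$ and $m(-\infty)=I$. It is holomorphic on the set of regular points.

If $\lambda$ is regular, every solution of \eqref{m eqn} has the form $me^{-ikx\sigma_3}ce^{ikx\sigma_3}$ with $c$ constant. Since $k\notin\R$, we conclude that
\begin{equation}\label{bounded solns}
\text{the bounded solutions of \eqref{m eqn} are $mc$, with $c$ constant and block diagonal.}
\end{equation}

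To control $m$ we need a lower bound on $a$. For $\kappa>0$, let
\[
\eta(\kappa;q)=\sqrt\kappa\int\frac{|\hat q(\xi)|\,d\xi}{\sqrt{4\kappa^2+\xi^2}}.
\]
This dominates the $L^\infty$ norms of $\sqrt\kappa(2\kappa+\p)^{-1}q^*$ and $\sqrt\kappa(2\kappa-\p)^{-1}q$. We have
\begin{equation}\label{eta}
\eta(\kappa;q)\lesssim\|q_{>N}\|_{L^2}+\sqrt{\tfrac N\kappa}\,\|q\|_{L^2}\qtq{and}\int_0^\infty\eta(\kappa;q)^2\,\tfrac{d\kappa}\kappa\lesssim\|q\|_{L^2}^2.
\end{equation}
The first bound is Cauchy--Schwarz. The second is Young's inequality on the multiplicative group $(0,\infty)$, on which $\eta$ is the convolution of $\sqrt\xi(|\hat q(\xi)|+|\hat q(-\xi)|)$ with an integrable kernel.

We say that $\kappa$ is a \emph{good scale} for $q\in B_M$ if
\[
\eta(\kappa;q)\leq\eta_0:=\tfrac1{4(3+M)}.
\]
By \eqref{eta}, there is $L_0=L_0(M)$ so that every interval $[K,L_0K]$ contains a good scale. Moreover, all sufficiently large $\kappa$ are good, uniformly on equicontinuous sets.

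\begin{lem}[Good scales]\label{l:Good}
Let $\kappa$ be a good scale for $q\in B_M$ and let $\lambda=e^{i\pi/4}\sqrt\kappa$. Then $u_\pm$ are everywhere invertible, and $\Gamma_\pm=v_\pm u_\pm^{-1}$ are the unique solutions of
\begin{equation}\label{Riccati}
\Gamma_-=-\tfrac\lambda{2\kappa+\p}\bigl(q^*+\Gamma_-q\Gamma_-\bigr)\qtq{and}\Gamma_+=-\tfrac\lambda{2\kappa-\p}\bigl(q+\Gamma_+q^*\Gamma_+\bigr)
\end{equation}
with $\|\Gamma_\pm\|_{L^\infty}\leq2\eta_0$. Moreover, $a(i\kappa;q)=e^{\alpha(\kappa;q)}$, where
\[
\alpha(\kappa;q):=\lambda\int\tr(q\Gamma_-)\,dx
\]
satisfies $|\alpha(\kappa;q)|\leq M$ and
\begin{equation}\label{alpha}
\biggl|\alpha(\kappa;q)+\int\frac{i\kappa|\hat q(\xi)|^2}{2\kappa-i\xi}\,d\xi\biggr|\leq2M\eta(\kappa;q)^2.
\end{equation}
\end{lem}

\begin{proof}
Write $\eta=\eta(\kappa;q)$. On the maximal interval $(-\infty,x_*)$ where $u_-$ is invertible,
\begin{equation}\label{Riccati ODE}
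\Gamma_-'=2i\lambda^2\Gamma_--\lambda q^*-\lambda\Gamma_-q\Gamma_-\qtq{and}\Gamma_-(-\infty)=0,
\end{equation}
which is the first equation in \eqref{Riccati}. Hence $X(x)=\sup_{y\leq x}|\Gamma_-(y)|$ obeys $X\leq\eta+\frac12\sqrt MX^2$, and a continuity argument gives $X\leq2\eta\leq\frac12$. By \eqref{Riccati}, the $L^2$ norm of $\Gamma_-$ on this interval is then at most $\sqrt{M/\kappa}$. As $u_-'=\lambda q\Gamma_-u_-$, we have
\[
\det u_-(x)=\exp\Bigl\{\lambda\int_{-\infty}^x\tr(q\Gamma_-)\,dy\Bigr\},
\]
and the exponent is at most $M$ in modulus. Thus $x_*=\infty$ and $a=e^\alpha$. Inserting \eqref{Riccati} into the definition of $\alpha$ gives \eqref{alpha}. Uniqueness holds because the right-hand side of \eqref{Riccati} has Lipschitz constant $2\sqrt M\eta_0<1$ on the stated ball of $L^\infty$. The argument for $\Gamma_+$ is the same.
\end{proof}

In particular $a\not\equiv0$, so almost every $\lambda$ is regular. For such $\lambda$, put
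\[
\beta(\lambda;q)=\log\,\sup_x\bigl(|m(x,\lambda;q)|+|m(x,\lambda;q)^{-1}|\bigr)\geq0.
\]

\begin{prop}[The averaged bound]\label{p:Average}
For all $q\in B_M$ and $\rho>0$,
\[
\int_{D_\rho}\sqrt{\beta(\lambda;q)}\,d^2\lambda\lesssim_M\rho^2.
\]
\end{prop}

\begin{proof}
We may sum over dyadic annuli, and $\beta$ is invariant under $\lambda\mapsto-\lambda$ and $\lambda\mapsto\bar\lambda$. So it suffices to integrate over the part of $\{\frac\rho2<|\lambda|<\rho\}$ in the first quadrant. There, Lemma~\ref{l:Jost} and Cramer's rule give
\[
\log^+|a|\lesssim_M\omega\qtq{and}\beta\lesssim_M\omega+\log^-|a|.
\]

Choose a good scale $\kappa\in[\rho^2,L_0\rho^2]$ and write $k=i\kappa\frac{1+\zeta}{1-\zeta}$ with $|\zeta|<1$. Then $\omega=\frac{|1-\zeta^2|}{1-|\zeta|^2}\leq\frac2{1-|\zeta|}$, while $\log|a|\geq-M$ at $\zeta=0$. By Jensen's formula, the average of $\log^-|a|$ over the circle $|\zeta|=r$ is $O_M(\frac1{1-r})$. The same then holds for $\beta$, and Cauchy--Schwarz gives
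\[
\int_{|\zeta|<1}\sqrt\beta\,d^2\zeta\lesssim_M\int_0^1\frac{dr}{\sqrt{1-r}}\lesssim1.
\]
To finish, observe that $|d\zeta/d\lambda|\geq\rho/(2\kappa)\geq1/(2L_0\rho)$ on the region in question.
\end{proof}

\section{The intertwining relation}\label{S:3}

In this section we show that \eqref{intro T} determines $\tilde q$ and is stable under weak limits. We pass from averaged bounds to pointwise bounds using a classical inequality of Hardy and Littlewood (see \cite{FS}), which is a relative of Levinson's $\log\log$ theorem \cite{Domar}. We include the short proof.

\begin{lem}\label{l:HL}
If $F$ is a matrix-valued function holomorphic near $\overline{D_{2\rho}}$, then
\[
\sup_{D_\rho}\log^+|F|\lesssim\biggl(\rho^{-2}\int_{D_{2\rho}}\sqrt{\log^+|F|}\,d^2\lambda\biggr)^2.
\]
\end{lem}

\begin{proof}
By scaling, take $\rho=1$. The function $f=\log^+|F|$ is continuous and subharmonic, and we may assume that it does not vanish identically on $D_2$. Let $\lambda_0$ maximize $(2-|\lambda|)^4f(\lambda)$ over $\overline{D_2}$ and put $\delta=\frac12(2-|\lambda_0|)$. On the disc of radius $\delta$ about $\lambda_0$ we have $f\leq16f(\lambda_0)$. Hence, by the mean value inequality,
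\[
f(\lambda_0)\leq\frac{4\sqrt{f(\lambda_0)}}{\pi\delta^2}\int_{D_2}\sqrt f\,d^2\lambda.
\]
The claim follows since $\sup_{D_1}f\leq16\delta^4f(\lambda_0)$.
\end{proof}

\begin{defn}\label{d:Rel}
Let $0<\rho\leq\infty$, and let $\varphi$ be holomorphic on $\{|k|<\rho^2\}$ with $\varphi(0)=0$. Given $q,\tilde q\in L^2$, we write $q\rel\varphi\tilde q$ on $D_\rho$ if, for every $x$, the function
\[
T(x,\lambda)=m(x,\lambda;\tilde q)\,e^{-i\varphi(\lambda^2)\sigma_3}\,m(x,\lambda;q)^{-1}
\]
extends holomorphically to $D_\rho$ from the points that are regular for both potentials. When no disc is mentioned, we mean $\rho=\infty$.
\end{defn}

As $\det T=e^{-i(r_1-r_2)\varphi}$, the inverse of $T$ is also holomorphic. Therefore
\begin{equation}\label{groupoid}
q\rel\varphi q_1\ \Longrightarrow\ q_1\rel{-\varphi}q,\qquad\text{and}\qquad q\rel\varphi q_1\rel\psi q_2\ \Longrightarrow\ q\rel{\varphi+\psi}q_2.
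\end{equation}
By \eqref{m eqn} and continuity, we also have
\begin{equation}\label{T in x}
T(x,\lambda)=U(x,\lambda;\tilde q)\,T(0,\lambda)\,U(x,\lambda;q)^{-1}\quad\text{for all $\lambda\in D_\rho$}.
\end{equation}

\begin{lem}\label{l:T}
If $q,\tilde q\in B_M$ and $q\rel\varphi\tilde q$ on $D_\rho$, then $T(x,0)=I$ for all $x$, and
\begin{equation}\label{T bound}
\sup_{x\in\R}\ \sup_{|\lambda|<r}\log^+|T(x,\lambda)|\lesssim_M1+\sup_{|k|\leq4r^2}|\varphi(k)|\quad\text{whenever $2r<\rho$}.
\end{equation}
\end{lem}

\begin{proof}
Almost everywhere, $\log^+|T|\leq\beta(\lambda;q)+\beta(\lambda;\tilde q)+|\varphi(\lambda^2)|$. So \eqref{T bound} follows from Proposition~\ref{p:Average} and Lemma~\ref{l:HL}. For almost every $\lambda$, we have $T(x,\lambda)\to e^{-i\varphi\sigma_3}$ as $x\to-\infty$. By \eqref{T bound} and Vitali's theorem, this also holds at $\lambda=0$, where $T$ is independent of $x$ by \eqref{T in x}.
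\end{proof}

\begin{prop}[Uniqueness]\label{p:Unique}
Let $\varphi\in\G$. If $q\rel\varphi q_1$ and $q\rel\varphi q_2$, then $q_1=q_2$.
\end{prop}

\begin{proof}
By \eqref{groupoid}, $q_1\rel0q_2$. By Lemma~\ref{l:T}, the corresponding $T(x,\cdot)$ is a bounded entire function that equals $I$ at the origin. Thus $T\equiv I$ and the two potentials have the same $m$. Then $q_1=q_2$ by \eqref{m eqn}.
\end{proof}

The function $m$ is not weakly continuous in $q$, because mass that escapes to $-\infty$ changes its normalization. The next result shows that this change cancels in $T$.

\begin{prop}[Weak stability]\label{p:Weak}
Suppose that $q_n\rel{\varphi_n}\tilde q_n$ on $D_{\rho_n}$, where $\rho_n\to\infty$ and $\varphi_n\to\varphi\in\G$ locally uniformly. If $q_n\wto q$ and $\tilde q_n\wto\tilde q$ in $L^2$, then $q\rel\varphi\tilde q$.
\end{prop}

\begin{proof}
All of the potentials lie in some $B_M$. By \eqref{T bound}, we may pass to a subsequence along which $T_n(0,\cdot)$ converges locally uniformly on $\C$. By \eqref{U weak} and \eqref{T in x}, $T_n(x,\lambda)$ then converges for all $x$ and $\lambda$. The limit $T$ is entire in $\lambda$, is bounded on $\R\times D_r$ for each $r$, and satisfies $T(x,0)=I$.

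By Fatou's lemma and Proposition~\ref{p:Average}, the function
\[
b(\lambda)=\liminf_{n\to\infty}\bigl[\beta(\lambda;q_n)+\beta(\lambda;\tilde q_n)\bigr]
\]
satisfies
\begin{equation}\label{Fatou}
\int_{D_r}\sqrt b\,d^2\lambda\lesssim_Mr^2\quad\text{for all $r>0$}.
\end{equation}
Thus almost every $\lambda$ is regular for all of the potentials and has $b(\lambda)<\infty$. Fix such a $\lambda$. Choose a subsequence, depending on $\lambda$, along which the lower limit is attained and $\beta(\lambda;q_n)$, $m(0,\lambda;q_n)$, and $m(0,\lambda;\tilde q_n)$ all converge. By \eqref{U weak} and \eqref{m eqn}, the functions $m(x,\lambda;q_n)$ and $m(x,\lambda;\tilde q_n)$ then converge pointwise to bounded solutions of \eqref{m eqn} for $q$ and $\tilde q$, of determinant one. By \eqref{bounded solns}, these limits are $m(x,\lambda;q)c$ and $m(x,\lambda;\tilde q)\tilde c$, with $c$ and $\tilde c$ block diagonal. Sending $x\to-\infty$ shows that $|\tilde c|\,|c^{-1}|\leq e^{b(\lambda)}$.

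Block diagonal matrices commute with $\sigma_3$. Setting $Y(\lambda)=\tilde cc^{-1}$, we therefore have
\begin{equation}\label{defect}
T(x,\lambda)=m(x,\lambda;\tilde q)\,Y(\lambda)\,e^{-i\varphi\sigma_3}\,m(x,\lambda;q)^{-1}\qtq{with}\log^+|Y|\leq b.
\end{equation}
In particular, $T(x,\lambda)e^{i\varphi\sigma_3}\to Y(\lambda)$ as $x\to-\infty$, for almost every $\lambda$. By Vitali's theorem, $Y$ agrees almost everywhere with an entire function that equals $I$ at the origin. By \eqref{Fatou} and Lemma~\ref{l:HL}, this function is bounded, and so is identically $I$. Thus \eqref{defect} holds with $Y=I$ almost everywhere, and by continuity at every point that is regular for $q$ and $\tilde q$.
\end{proof}

We end the section by connecting Definition~\ref{d:Rel} with Lax pairs.

\begin{lem}\label{l:Lax}
Let $J\ni0$ be an interval, let $q\in C^1(J;L^2)$, and let $\varphi$, $\rho$ be as in Definition~\ref{d:Rel}. Suppose that
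\begin{equation}\label{ZC}
\lambda\tfrac d{dt}V=P'-[A,P]\qtq{with}P=-i\varphi(\lambda^2)\sigma_3+\sum_\nu f_\nu(\lambda)P_\nu(t,x),
\end{equation}
where the sum is finite, the $f_\nu$ are holomorphic on $D_\rho$, and $P_\nu\in C(J;H^1)$. Then $q(0)\rel{t\varphi}q(t)$ on $D_\rho$ and $a(\cdot\,;q(t))=a(\cdot\,;q(0))$ for all $t\in J$.
\end{lem}

\begin{proof}
Solve $\frac d{dt}T=PT$ with $T|_{t=0}=I$. The solution is holomorphic in $\lambda\in D_\rho$, and $T-e^{-it\varphi\sigma_3}\in C^1(J;H^1)$. By \eqref{ZC}, the function $Z=T'-A(t)T+TA(0)$ solves $\frac d{dt}Z=PZ$ in $L^2$ with $Z|_{t=0}=0$. Hence $Z=0$.

Let $\lambda\in D_\rho$ be regular for $q(0)$ and $q(t)$. Since $Z=0$, the matrix $Tm(\cdot,\lambda;q(0))e^{it\varphi\sigma_3}$ is a bounded solution of \eqref{m eqn} for $q(t)$, and it tends to $I$ at $-\infty$. By \eqref{bounded solns}, it equals $m(\cdot,\lambda;q(t))$. This is the first claim. When $k\in\C^+$, sending $x\to+\infty$ shows that $u_-(+\infty)$ is the same for the two potentials. The second claim follows by analytic continuation.
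\end{proof}

\section{Construction of the flows}\label{S:4}

We first treat rational dispersion relations, for which the evolution is an ordinary differential equation in $L^2$.

At regular points, let $R(\lambda)=m\sigma_3m^{-1}$. Then
\begin{equation}\label{R}
R'=[A,R],\quad R^2=I,\quad R(-\lambda)=\sigma_3R(\lambda)\sigma_3,\quad R(\bar\lambda)=R(\lambda)^*.
\end{equation}
At the point $\lambda=\mu$, the first of these reads
\begin{equation}\label{R parts}
R_d'=\mu[V,R_o]\qtq{and}R_o'=-2i\mu^2\sigma_3R_o+\mu[V,R_d].
\end{equation}
For $\mu^2\in\C^+$ we have $R-\sigma_3=[W,\sigma_3]W^{-1}$, and $[W,\sigma_3]$ involves only $v_\pm$. By Lemma~\ref{l:Jost}, Cramer's rule, and \eqref{R parts}, the map $q\mapsto R(\mu)-\sigma_3\in H^1$ is therefore bounded and Lipschitz on $\{q\in B_M:|a(\mu^2;q)|\geq\delta\}$, for any $M,\delta>0$.

Now consider
\begin{equation}\label{rational}
\varphi(k)=\sum_z\frac{c_zk}{k-z},
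\end{equation}
where $z$ runs over a finite subset of $\C\setminus\R$ that is closed under conjugation, and $c_{\bar z}=\overline{c_z}$. We associate to $\varphi$ the evolution
\begin{equation}\label{reg flow}
\tfrac d{dt}V=i\sum_zc_z\mu^{-1}R_o(\mu)',\qquad\mu^2=z.
\end{equation}
By \eqref{R}, the right-hand side does not depend on the choice of square roots and is skew-Hermitian. As it is also off-diagonal, \eqref{reg flow} is an equation for $q$.

\begin{prop}[Regularized flows]\label{p:Reg}
Let $q_0\in L^2$ satisfy $a(z;q_0)\neq0$ at each pole $z\in\C^+$ of \eqref{rational}. Then \eqref{reg flow} has a solution $q\in C^1(\R;L^2)$ with $q(0)=q_0$. It conserves $M$ and $a$, and
\[
q_0\rel{t\varphi}q(t)\text{ on $D_\rho$},\qtq{where}\rho^2=\min|z|.
\]
If $\langle x\rangle q_0\in L^2$, then $\langle x\rangle q(t)\in L^2$ for all $t$.
\end{prop}

\begin{proof}
Picard's theorem gives a solution for a time that depends only on $\varphi$, on $M(q_0)$, and on the numbers $|a(z;q_0)|$. From \eqref{R parts}, we find that $\Pi=\lambda^2R_d(\mu)+\lambda\mu R_o(\mu)$ satisfies
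\[
\Pi'-[A(\lambda),\Pi]=-\lambda(\lambda^2-\mu^2)\mu^{-1}R_o(\mu)'.
\]
Thus \eqref{ZC} holds with
\[
P=-i\sum_zc_z\frac{\lambda^2R_d(\mu)+\lambda\mu R_o(\mu)}{\lambda^2-z}.
\]
Lemma~\ref{l:Lax} now gives the relation on $D_\rho$ and the conservation of $a$. Next, \eqref{R parts} yields $\tr(VR_o')=i\mu\tr(\sigma_3R_d)'$, which integrates to zero because $R\to\sigma_3$ at $\pm\infty$. As $\tr V^2=-2|q|^2$, the mass is conserved. Hence the solution is global.

Lastly, \eqref{R parts} exhibits $R_o$ as the convolution of $\mu[V,R_d]$ with an exponentially decaying kernel, and $R_d$ is bounded along the solution. Hence $\|wR_o'\|_{L^2}\lesssim\|wq\|_{L^2}$ for $w=\min\{\langle x\rangle,L\}$, uniformly in $L\geq1$. We apply Gronwall's inequality and send $L\to\infty$.
\end{proof}

The following result contains parts (i) and (ii) of Theorem~\ref{t:Main}, as well as the case $s=0$ of part (iv).

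\begin{prop}[The group action]\label{p:Action}
For each $\varphi\in\G$ and $q\in L^2$ there is exactly one $\tilde q\in L^2$ with $q\rel\varphi\tilde q$; we call it $\Phi_\varphi q$. This defines an action of $\G$ that conserves $M$ and $a$.

Moreover, suppose that $q_n\rel{\varphi_n}\tilde q_n$ on $D_{\rho_n}$, where $M(\tilde q_n)=M(q_n)$, $\rho_n\to\infty$, and $\varphi_n\to\varphi$ locally uniformly. If $q_n\to q$ weakly in $L^2$, then $\tilde q_n\to\Phi_\varphi q$ weakly. If $q_n\to q$ strongly in $L^2$, then $\tilde q_n\to\Phi_\varphi q$ strongly.
\end{prop}

\begin{proof}
Let $p_n$ be the Taylor polynomial of $\varphi$ of degree $n$. Choose $\kappa_n\to\infty$ so that all $\kappa\geq\kappa_n$ are good scales for $q$, and set
\[
\varphi^{(n)}(k)=p_n(k)\prod_{\ell=1}^n\Bigl(1+\frac{k^2}{\ell^2\kappa_n^2}\Bigr)^{-1}.
\]
These functions converge to $\varphi$ locally uniformly. They have the form \eqref{rational}, by the partial fraction expansion of $\varphi^{(n)}(k)/k$. Let $q^{(n)}$ be the value at $t=1$ of the solution with data $q$ provided by Proposition~\ref{p:Reg}. As $M(q^{(n)})=M(q)$, a subsequence converges weakly to some $\tilde q$ with $M(\tilde q)\leq M(q)$. Proposition~\ref{p:Weak} gives $q\rel\varphi\tilde q$, and Proposition~\ref{p:Unique} shows that $\tilde q$ is unique.

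The group law follows from uniqueness and \eqref{groupoid}. We have shown that no $\Phi_\varphi$ increases the mass, so
\[
M(q)=M(\Phi_{-\varphi}\Phi_\varphi q)\leq M(\Phi_\varphi q)\leq M(q).
\]

Now consider $q_n$ and $\tilde q_n$ as in the statement, with $q_n\wto q$. The sequence $\tilde q_n$ is bounded, and by Propositions~\ref{p:Unique} and~\ref{p:Weak} its only weak limit point is $\Phi_\varphi q$. If $q_n\to q$ strongly, then also $M(\tilde q_n)\to M(q)=M(\Phi_\varphi q)$, so the convergence is strong. In particular,
\begin{equation}\label{approximants}
q^{(n)}\to\Phi_\varphi q\quad\text{in $L^2$},
\end{equation}
which shows that $\Phi_\varphi$ conserves $a$.
\end{proof}

\section{Equicontinuity}\label{S:5}

In this section we prove Theorem~\ref{t:Main}(iii) in a quantitative form. For integers $n\geq1$, define
\[
E_{n,\kappa}(q)=\int w_n\bigl(\tfrac\xi\kappa\bigr)|\hat q(\xi)|^2\,d\xi\qtq{with}w_n(\xi)=\prod_{\tau=1}^n\frac{\xi^2}{4\tau^2+\xi^2}.
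\]
At a good scale, \eqref{alpha} gives
\begin{equation}\label{alpha E}
\bigl|M(q)+2\Im\alpha(\kappa;q)-E_{1,\kappa}(q)\bigr|\leq4M\eta(\kappa;q)^2.
\end{equation}
The difficulty is that the value $a(i\kappa)$ determines $\alpha(\kappa)$ only modulo $2\pi i$. We resolve this by finding a path from $0$ to $i\kappa$ on which $a$ cannot vanish.

If $q\in L^1\cap L^2$, then the iteration for \eqref{Volterra} also converges when $k$ is real, since $h\leq\|q\|_{L^1}$. It shows that $a(k;\theta q)=\det u_-(+\infty)$ is continuous in $(k,\theta)\in\overline{\C^+}\times[0,1]$, and equals $1$ when $k=0$ or $\theta=0$.

\begin{lem}[A zero-free path]\label{l:Path}
Let $\kappa$ be a good scale for $q\in B_M\cap L^1$. Then $a(k;q)$ does not vanish on
\[
\mathcal Z=[-\kappa,0]\cup\bigl\{\kappa e^{i\vartheta}:\tfrac\pi2\leq\vartheta\leq\pi\bigr\}.
\]
\end{lem}

\begin{proof}
For $k\leq0$, the parameter $\lambda$ is imaginary and so $u_-^*u_--v_-^*v_-\equiv I$. Hence $|a(k)|\geq1$.

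On the arc we adapt an argument from \cite[\S3]{HKV}. Suppose that $a(k)=0$ with $k\in\C^+$ on the arc, and take $\lambda$ in the first quadrant, so that $\Im\lambda\geq\sqrt{\kappa/2}$. The columns of $W$ are then dependent, which yields an exponentially decaying solution $\psi=(\psi_1,\psi_2)$ of \eqref{KN} with $\|\psi\|_{L^2}=1$. From \eqref{KN} and the bound $\|\psi\|_{L^\infty}^2\leq\|\psi'\|_{L^2}$, we get $\|\psi'\|_{L^2}\leq(2+M)\kappa$. Integrating $(\psi^*\sigma_3\psi)'$ and dividing by $\Re\lambda>0$ gives
\[
\Im\lambda=-\Re\int\psi_1^*q\psi_2\,dx.
\]
Write $q=(2\kappa-\p)g$, where $\|g\|_{L^\infty}\leq\eta_0/\sqrt\kappa$, and integrate by parts. This shows that $\Im\lambda\leq(3+M)\eta_0\sqrt\kappa=\frac14\sqrt\kappa$, a contradiction.
\end{proof}

\begin{prop}\label{p:Equi}
For all $q\in B_M$, $\varphi\in\G$, $\kappa>0$, and $L\geq2$,
\begin{equation}\label{equi}
E_{1,L\kappa}(\Phi_\varphi q)\leq E_{1,\kappa}(q)+\frac{C(M)}{\log L}.
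\end{equation}
\end{prop}

\begin{proof}
By density and continuity, we may assume that $q\in C_c^\infty$. By \eqref{approximants} and Proposition~\ref{p:Reg}, it then suffices to prove \eqref{equi} with $\Phi_\varphi q$ replaced by any $\tilde q\in L^1\cap L^2$ that has the same mass and the same function $a$ as $q$. As $E_{1,L\kappa}\leq M$, we may also assume that $L$ is large, depending on $M$.

By \eqref{eta}, there is $\kappa'\in[\kappa,L\kappa]$ with
\[
\eta(\kappa';q)^2+\eta(\kappa';\tilde q)^2\lesssim\frac M{\log L}.
\]
This is a good scale for $\theta q$ and $\theta\tilde q$ whenever $0\leq\theta\leq1$. Let $\mathcal Z$ be the path at scale $\kappa'$. By Lemma~\ref{l:Path}, $a(k;\theta q)$ has a continuous logarithm on $\mathcal Z\times[0,1]$ that vanishes when $k=0$ or $\theta=0$. At $k=i\kappa'$ this logarithm equals $\alpha(\kappa';\theta q)$, since both are continuous in $\theta$ and vanish at $\theta=0$.

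Thus $\alpha(\kappa';q)$ is obtained by continuing $\log a(k;q)$ along $\mathcal Z$ from $k=0$. The same is true for $\tilde q$, and so $\alpha(\kappa';q)=\alpha(\kappa';\tilde q)$. The claim now follows from \eqref{alpha E}, because $E_{1,\kappa}$ is nonincreasing in $\kappa$.
\end{proof}

A set $Q\subseteq B_M$ is equicontinuous if and only if $E_{1,\kappa}\to0$ uniformly on $Q$ as $\kappa\to\infty$. So Proposition~\ref{p:Equi} proves Theorem~\ref{t:Main}(iii).

\section{Propagation of regularity}\label{S:6}

We now turn to Theorem~\ref{t:Main}(iv). As in \cite{BLP,KVZ,KT}, we build conserved quantities from values of $\log a$ at high frequency.

\begin{prop}\label{p:Hs}
Let $Q\subseteq B_M$ be equicontinuous and let $n\geq1$. There are constants $\kappa_0$ and $C$ so that if $q,\tilde q\in Q$ have the same mass and the same function $a$, then
\[
E_{n,\kappa}(\tilde q)\leq3E_{n,\kappa}(q)+C\kappa^{-2n}\quad\text{for all $\kappa\geq\kappa_0$}.
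\]
\end{prop}

The proof requires two lemmas.

\begin{lem}\label{l:Product}
Let $Q\subseteq B_M$ be equicontinuous, $2\leq\ell\leq2n+1$, and $\eps>0$. If the integers $0\leq\gamma_1,\dots,\gamma_{2\ell}\leq n$ sum to $2n+1-\ell$, then
\[
\int\prod_{i=1}^{2\ell}\bigl|\p^{\gamma_i}f(x-h_i)\bigr|\,dx\leq\eps\|\p^nf\|_{L^2}^2+C_\eps
\]
uniformly for $f\in Q\cap H^n$ and $h\in\R^{2\ell}$.
\end{lem}

\begin{proof}
Let $D=1+\|\p^nf\|_{L^2}$. For $\gamma\leq n$ we have $\|\p^\gamma f\|_{L^2}\lesssim_MD^{\gamma/n}$. For $\gamma<n$, splitting $f$ at a large frequency and using equicontinuity gives
\[
\|\p^\gamma f\|_{L^\infty}\leq\eps D^{(\gamma+\frac12)/n}+C_\eps.
\]
At most one $\gamma_i$ equals $n$. Place the two factors with the most derivatives in $L^2$ and the remaining $2\ell-2\geq2$ factors in $L^\infty$. The exponents of $D$ sum to $2$, so we obtain the bound $O(\eps D^2+C_\eps D^{2-\frac1{2n}})$. The claim follows from Young's inequality.
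\end{proof}

For $f\in H^\infty$, the differential equation in \eqref{Riccati ODE} with $q=f$ has a formal solution $G=\sum_{p\geq0}\lambda^{-2p-1}G_p$, whose coefficients are determined by
\[
2iG_0=f^*\qtq{and}2iG_{p+1}=G_p'+\sum_{p_1+p_2=p}G_{p_1}fG_{p_2}.
\]

\begin{lem}\label{l:Real}
For every $p\geq0$, the number $\int\tr(fG_p)\,dx$ is purely imaginary.
\end{lem}

\begin{proof}
Treat $\lambda$ as a real indeterminate. The equation for $G$ gives
\[
(I+G^*G)'=-\lambda\bigl[(I+G^*G)fG+G^*f^*(I+G^*G)\bigr].
\]
Hence $\p_x\tr\log(I+G^*G)=-2\lambda\Re\tr(fG)$ as formal series. We integrate each coefficient.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Hs}]
Enlarging $Q$, we may assume that it is closed under frequency restriction. Below, $o(1)$ refers to $\kappa\to\infty$ and is uniform on $Q$.

For large $\kappa$, the functions $\alpha(\kappa;q)$ and $\alpha(\kappa;\tilde q)$ are continuous and have the same exponential. By \eqref{alpha}, they have the same limit $-\frac i2M(q)$. Hence they are equal. By partial fractions, there are real $c_\tau$ with
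\begin{equation}\label{moments}
w_n(\xi)=\sum_{\tau=1}^n\frac{c_\tau\xi^2}{4\tau^2+\xi^2},\qtq{and then}\sum_{\tau=1}^nc_\tau\tau^{-2p}=0\quad\text{for $1\leq p<n$}.
\end{equation}
So it suffices to show that for all $q\in Q$ and all large $\kappa$,
\begin{equation}\label{Hs goal}
\Bigl|\sum_{\tau=1}^nc_\tau\bigl[M(q)+2\Im\alpha(\tau\kappa;q)\bigr]-E_{n,\kappa}(q)\Bigr|\leq\tfrac12E_{n,\kappa}(q)+C\kappa^{-2n}.
\end{equation}

We begin by expanding $\alpha$ in powers of $q$. Let $S=2\kappa(2\kappa+\p)^{-1}$, which is an average of translations:
\begin{equation}\label{S}
Sf(x)=\int_0^\infty f\bigl(x-\tfrac h\kappa\bigr)\,2e^{-2h}\,dh.
\end{equation}
Put $g_1=Sq^*$ and $g_\ell=S\sum_{\ell_1+\ell_2=\ell}g_{\ell_1}qg_{\ell_2}$. Iterating \eqref{Riccati} leads to
\begin{equation}\label{series}
\Gamma_-=-\tfrac\lambda{2\kappa}\sum_{\ell\geq1}\bigl(\tfrac i{4\kappa}\bigr)^{\ell-1}g_\ell,\qquad
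\alpha=\sum_{\ell\geq1}\alpha_\ell,\qquad
\alpha_\ell=-\tfrac i2\bigl(\tfrac i{4\kappa}\bigr)^{\ell-1}\!\int\tr(qg_\ell)\,dx.
\end{equation}
To justify this, let $I_\nu=[\frac\nu\kappa,\frac{\nu+1}\kappa]$ for $\nu\in\Z$, and let $\|f\|_{p,\kappa}$ be the $\ell^p_\nu$ norm of $\|f\|_{L^2(I_\nu)}$. By equicontinuity, $\|q\|_{\infty,\kappa}=o(1)$. Also,
\[
\|Sf\|_{L^\infty(I_\nu)}\lesssim\sqrt\kappa\sum_{\nu'}e^{-|\nu-\nu'|}\|f\|_{L^2(I_{\nu'})}.
\]
The function $g_\ell$ is a sum of at most $4^\ell$ terms, each containing $2\ell-1$ copies of $S$. Thus $\|g_\ell\|_{L^\infty}\leq C^\ell\kappa^{\ell-\frac12}\|q\|_{\infty,\kappa}^{2\ell-1}$. So for large $\kappa$ the first series converges to a small solution of \eqref{Riccati}, which is $\Gamma_-$ by Lemma~\ref{l:Good}. By the H\"older and Young inequalities, the multilinear form underlying $\alpha_\ell$ obeys
\begin{equation}\label{multilinear}
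|\alpha_\ell(\kappa;f_1,\dots,f_{2\ell})|\leq C^\ell\prod_{i=1}^{2\ell}\|f_i\|_{p_i,\kappa}\qtq{whenever}\sum\tfrac1{p_i}=1.
\end{equation}

As $M(q)+2\Im\alpha_1(\kappa;q)=E_{1,\kappa}(q)$, the terms with $\ell=1$ cancel $E_{n,\kappa}(q)$ on the left of \eqref{Hs goal}. To treat the others, let $f=q_{\leq4n\kappa}$, let $\kappa'=\tau\kappa$ with $1\leq\tau\leq n$, and note that
\[
\kappa^{-2n}\|\p^nf\|_{L^2}^2+\|q_{>\kappa}\|_{L^2}^2\lesssim_nE_{n,\kappa}(q).
\]

For $\ell\geq2n+1$, we use \eqref{multilinear} with $4n+2$ of the exponents equal to $4n+2$. Lemma~\ref{l:Product} then gives
\begin{align*}
\sum_{\ell\geq2n+1}|\alpha_\ell(\kappa';q)|\lesssim\|q\|_{4n+2,\kappa'}^{4n+2}
&\lesssim\kappa^{-2n}\int|f|^{4n+2}\,dx+\|q-f\|_{L^2}^{4n+2}\\
&\lesssim\bigl(\eps+o(1)\bigr)E_{n,\kappa}(q)+C_\eps\kappa^{-2n}.
\end{align*}

Now let $2\leq\ell\leq2n$. The difference $\alpha_\ell(\kappa';q)-\alpha_\ell(\kappa';f)$ is a sum of terms that each have an entry equal to $q-f$. Split the other entries at frequency $\kappa$. There are fewer than $4n$ of them, so the term in which they all have frequency at most $\kappa$ vanishes. Every other term has two entries of frequency greater than $\kappa$. Placing these in $\|\cdot\|_{2,\kappa'}$ and the rest in $\|\cdot\|_{\infty,\kappa'}$, we get
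\[
|\alpha_\ell(\kappa';q)-\alpha_\ell(\kappa';f)|\leq o(1)\,E_{n,\kappa}(q).
\]

It remains to consider $\alpha_\ell(\kappa';f)$. By \eqref{S}, there is a complex measure $\mu_\ell$ on $\R^{2\ell}$, independent of $\kappa'$ and $f$ and with all moments finite, so that
\[
\alpha_\ell(\kappa';f)=(\kappa')^{1-\ell}\int F\bigl(\tfrac h{\kappa'}\bigr)\,d\mu_\ell(h),
\]
where
\[
F(h)=\int\tr\bigl[f(x-h_1)f^*(x-h_2)\cdots f^*(x-h_{2\ell})\bigr]\,dx.
\]
Expand $F$ in a Taylor polynomial of degree $2n-\ell$. In each derivative of $F$ of order $2n+1-\ell$, we may integrate by parts so that no factor carries more than $n$ derivatives. Lemma~\ref{l:Product} then yields
\[
\alpha_\ell(\kappa';f)=\sum_{p=\ell-1}^{2n-1}(\kappa')^{-p}\alpha_{\ell,p}(f)+O\bigl(\eps E_{n,\kappa}(q)+C_\eps\kappa^{-2n}\bigr),
\]
with coefficients $\alpha_{\ell,p}(f)$ that do not depend on $\tau$. This Taylor expansion amounts to replacing each $S$ by the formal series $\sum_p(-\p/2\kappa')^p$, which turns the series for $\Gamma_-$ in \eqref{series} into the formal solution $G$. Thus $\alpha_{\ell,p}(f)$ is the part of $i^{-p}\int\tr(fG_p)\,dx$ that has degree $2\ell$ in $f$.

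By Lemma~\ref{l:Real}, applied to real multiples of $f$, the coefficients with $p$ odd are real and do not contribute to \eqref{Hs goal}. Those with $p$ even have $2\leq p\leq2n-2$, and cancel in the sum over $\tau$ by \eqref{moments}. Choosing $\eps$ small and then $\kappa_0$ large proves \eqref{Hs goal}.
\end{proof}

Fix $s>0$ and an integer $n>s$. Multiplying the conclusion of Proposition~\ref{p:Hs} by $\kappa^{2s-1}$ and integrating over $\kappa\geq K\geq\kappa_0$, we obtain
\begin{equation}\label{tails}
\|\tilde q_{>K}\|_{\dot H^s}^2\lesssim\int|\xi|^{2s}\min\bigl\{1,\tfrac{|\xi|}K\bigr\}^{2n-2s}|\hat q(\xi)|^2\,d\xi+K^{2s-2n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:Main}\textup{(iv)}]
The case $s=0$ is contained in Proposition~\ref{p:Action}. For $s>0$, a ball in $H^s$ is equicontinuous, and by part (iii) so is its orbit $Q$ under $\G$. Thus \eqref{tails} applies with $\tilde q=\Phi_\varphi q$. Taking $K=\kappa_0$ and using the conservation of mass gives the uniform bound. As $K\to\infty$, the right-hand side of \eqref{tails} tends to zero uniformly for $q$ in compact subsets of $H^s$. So continuity in $L^2$ implies continuity in $H^s$.
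\end{proof}

\section{Classical solutions}\label{S:7}

It remains to identify the flows $\Phi_{t\varphi}$ with those of the hierarchy. The link is provided by the behavior of $R$ for large $\lambda$.

\begin{lem}\label{l:Expand}
Let $\lambda=e^{\pm i\pi/4}\sqrt\kappa$. As $\kappa\to\infty$, we have the asymptotic expansion $R(\lambda)-\sigma_3\sim\sum_{n\geq1}\lambda^{-n}R_n$ in every $H^s$, uniformly for $q$ in bounded subsets of $H^\infty$. The matrices $R_n$ are Hermitian, block diagonal for even $n$, and off-diagonal for odd $n$. With $R_{-1}=0$, they satisfy
\begin{equation}\label{Rn}
R_n'=-i[\sigma_3,R_{n+2}]+[V,R_{n+1}]\quad\text{for all $n\geq-1$}.
\end{equation}
\end{lem}

\begin{proof}
Take the plus sign first. For $s\geq1$ and $\kappa$ large, the right-hand sides of \eqref{Riccati} are contractions on a ball of radius $O(\kappa^{-1/2})$ in $H^s$. By Lemma~\ref{l:Good}, it follows that $\Gamma_\pm=O(|\lambda|^{-1})$ in every $H^s$. Now write \eqref{Riccati ODE} as
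\[
\Gamma_-=\tfrac1{2i\lambda^2}\bigl(\Gamma_-'+\lambda q^*+\lambda\Gamma_-q\Gamma_-\bigr).
\]
Each substitution of this identity into itself gains a factor $\lambda^{-2}$ at the cost of one derivative. So $\Gamma_-$ has an expansion in odd powers of $\lambda^{-1}$, and the same holds for $\Gamma_+$. Since
\[
R=\begin{bmatrix}I&\Gamma_+\\\Gamma_-&I\end{bmatrix}\sigma_3\begin{bmatrix}I&\Gamma_+\\\Gamma_-&I\end{bmatrix}^{-1},
\]
the function $R$ has an expansion with leading term $\sigma_3$ and the stated block structure. Its coefficients obey \eqref{Rn} because $R'=[A,R]$. Together with $R^2=I$, this gives $R_1=iV$ and the recursion \eqref{recursion}.

By \eqref{R}, on the other ray $R$ has an expansion with coefficients $R_n^*$. These obey the same recursion, so $R_n^*=R_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Main}\textup{(v)}]
Let $\varphi(k)=2^{j-1}k^j$. For $1\leq n\leq2j-1$, the polynomial $R_n$ involves at most $j-1$ derivatives of $q$, so $q\mapsto R_n$ is continuous from $H^j$ to $H^1$. By \eqref{Rn}, the matrix
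\[
P=-i2^{j-1}\sum_{n=0}^{2j-1}\lambda^{2j-n}R_n\qtq{satisfies}P'-[A,P]=-i2^{j-1}\lambda R_{2j-1}'
\]
for $q\in H^\infty$, and by density for $q\in H^j$. Hence Lemma~\ref{l:Lax} applies to any solution $q\in C_tH^j$ of \eqref{Hj}, and gives $q(t)=\Phi_{t\varphi}q(0)$. This proves uniqueness.

For existence, part (iv) allows us to assume that $q_0\in H^\infty$. For large integers $\kappa$, let $q_\kappa(t)$ be the solution of \eqref{reg flow} with data $q_0$ and dispersion relation
\[
\varphi_\kappa(k)=2^{j-1}k^j\prod_{\ell=1}^j\Bigl(1+\frac{k^2}{\ell^2\kappa^2}\Bigr)^{-1}=\sum_z\frac{c_zk}{k-z}.
\]
By Proposition~\ref{p:Action}, $q_\kappa(t_\kappa)\to\Phi_{t\varphi}q_0$ in $L^2$ whenever $t_\kappa\to t$. So $q_\kappa(t)\to\Phi_{t\varphi}q_0$ in $C([-t_0,t_0];L^2)$ for each $t_0>0$. In particular, the set $\{q_\kappa(t):|t|\leq t_0\}$ is precompact in $L^2$, and hence equicontinuous. Its elements have the same mass and the same function $a$ as $q_0$. By \eqref{tails}, it is bounded in every $H^s$, and so the convergence holds in $C([-t_0,t_0];H^s)$ for every $s$.

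By scaling, $c_z=O(\kappa^j)$. Comparing Taylor coefficients at $k=0$ shows that $\sum_zc_zz^{-n}$ vanishes for $1\leq n<j$ and equals $-2^{j-1}$ for $n=j$. By Lemma~\ref{l:Expand},
\[
\mu^{-1}R_o(\mu)=\sum_{n=1}^jz^{-n}R_{2n-1}+O(\kappa^{-j-1})\quad\text{in $H^1$},
\]
uniformly along the solutions $q_\kappa$ for $|t|\leq t_0$. Thus the right-hand side of \eqref{reg flow} equals $-i2^{j-1}R_{2j-1}'+O(\kappa^{-1})$ in $L^2$. Integrating in time and sending $\kappa\to\infty$, we conclude that $\Phi_{t\varphi}q_0$ solves \eqref{Hj}.
\end{proof}

\end{document}
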